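\documentclass[11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Power spectra and entropy of analytic flows]{Power spectra of analytic flows and a sharp refinement of Ruelle's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D25, Secondary 37A35, 37A30, 60G25}
\keywords{Power spectrum, Metric entropy, Lyapunov exponents, Analytic flows, Gevrey classes, Logarithmic integral}

\begin{abstract}
Power spectra of chaotic flows are observed to decay exponentially at high frequency. We prove that positive entropy forces this behavior, and we find the optimal restriction on the rate. Consider a real analytic flow, an ergodic measure with compact support, and an analytic observable whose spectral density decays like $e^{-\tau|\omega|}$ on logarithmic average. We show that the entropy of the observed signal is at most $\sum\min\{\lambda_i,\pi/\tau\}$, where $\lambda_i$ runs over the positive Lyapunov exponents. Equality occurs for every choice of the exponents and of $\tau$. For observables of Gevrey class $s$ the inequality holds with $s\pi$ in place of $\pi$, while a $C^\infty$ observable can have positive entropy and a Gaussian spectral tail.
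\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the high-frequency behavior of signals produced by a real analytic flow. We relate the decay of the power spectrum, which records only two-point correlations, to the entropy and the Lyapunov exponents. Our tools are smooth ergodic theory and linear prediction, and we need no information on the singularities of trajectories in complex time. As a consequence, the spectrum of an analytic signal of positive entropy decays exponentially and no faster.

We first fix the setting. Let $(\varphi_t)$ be the flow of a real analytic vector field on a real analytic manifold $M$ of dimension $d$. Let $\mu$ be an ergodic invariant probability measure with compact support $\Lambda$. We write $h_\mu$ for the entropy of $\varphi_1$, $\lambda_1\ge\dots\ge\lambda_d$ for the Lyapunov exponents, and $u$ for the number of positive ones. An \emph{observable} is a smooth real function $f$ on a neighborhood of $\Lambda$. It is of \emph{Gevrey class} $s\ge1$ if locally $|\partial^\alpha f|\le C^{|\alpha|+1}(\alpha!)^s$ in analytic charts. The class $s=1$ consists of the analytic functions.

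The \emph{signal} of $f$ is the stationary process $f_t:=f\circ\varphi_t$. It generates an invariant $\sigma$-algebra $\cA_f$, and we denote by $h_\mu(f)$ the entropy of $\varphi_1$ on $\cA_f$. The \emph{power spectrum} is the even measure $\sigma_f$ on $\R$ defined by
\[
\int f_t\,f\,d\mu=\int_\R e^{-i\omega t}\,d\sigma_f(\omega).
\]
Let $S_f$ be the density of its absolutely continuous part. We define the \emph{decay rate} by
\[
\tau(f):=\limsup_{R\to\infty}\frac1{\log R}\int_0^R\log^+\frac1{S_f(\omega)}\,\frac{d\omega}{1+\omega^2}\ \in[0,\infty].
\]
If $S_f(\omega)=e^{-(\tau+o(1))|\omega|}$ and $\log S_f$ is locally integrable, then $\tau(f)=\tau$. If $S_f$ decays faster than every exponential, or vanishes on a set of positive measure, then $\tau(f)=\infty$.

Exponential spectra appear in many simulations and experiments, and they are used as a signature of deterministic chaos \cite{FM,Sig,MM,EHF}. Frisch and Morf \cite{FM} related them to singularities in complex time. Sigeti \cite{Sig} proposed, on numerical grounds, that the rate is tied to the positive Lyapunov exponents. An exponential upper bound follows easily from analyticity, so the problem is to bound the spectrum from below. Elsayed, Hess and Fine \cite[Section I]{EHF} pointed out that the existence of exponential tails had not been proved, and that no quantitative connection with the exponents was known.

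The closest earlier results that we know are the following. Cheskidov, Jolly and Van Vleck \cite{CJV} supported one side of Sigeti's relation by bounding a rate of volume distortion in terms of the radius of analyticity of trajectories. Parker, Cao, Avdoshkin, Scaffidi and Altman \cite{PCASA} bounded the growth of perturbations in spin systems under the hypothesis that the Lanczos coefficients of the power spectrum are asymptotically linear. The next theorem applies to every analytic flow and assumes no regularity of the spectrum.

\begin{theorem}\label{thm:main}
For every observable $f$ of Gevrey class $s\ge1$,
\begin{equation}\label{eq:main}
h_\mu(f)\le\sum_{i=1}^u\min\Big\{\lambda_i,\ \frac{s\pi}{\tau(f)}\Big\}.
\end{equation}
Here $1/0=\infty$ and $1/\infty=0$.
\end{theorem}

Ruelle's inequality \cite{Ru} gives \eqref{eq:main} without the truncation. Thus each unstable direction contributes at most $\pi/\tau(f)$ to the entropy of an analytic signal, however strongly it is expanded. The measure need not be hyperbolic or smooth along unstable manifolds, and $\Lambda$ need not be an attractor. For $s>1$, the signal need not extend to complex times at all.

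The proof uses the filtration by degree of the polynomials on an unstable manifold. In suitable coordinates, $f_t$ approaches the polynomials of degree less than $n$ as $t\to-\infty$, at an exponential rate proportional to $n$. A quantitative form of Krein's prediction theorem \cite{Kr} keeps $f_t$ close to these polynomials until a time of order $\tau(f)\log n$. Counting their sign patterns then bounds the entropy.

For analytic observables we obtain the following answer to the problem above.

\begin{theorem}\label{thm:exp}
Let $f$ be an analytic observable with $h_\mu(f)>0$.
\begin{enumerate}
\item We have $0<\tau(f)\le\pi u/h_\mu(f)$, and $\log S_f$ is locally integrable. There is $b>0$ such that, for every $\delta>0$,
\[
\exp\Big(-\frac{\pi u}{\delta\,h_\mu(f)}\,\omega\Big)\le S_f(\omega)\le e^{-b\omega}
\]
for all $\omega>0$ outside a set of upper logarithmic density at most $\delta$.
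\item If $u=1$, then $h_\mu(f)=h_\mu$, and hence $\tau(f)\le\pi/h_\mu$.
\item If $h_\mu(f)=\lambda_1+\dots+\lambda_u$, then $\tau(f)\le\pi/\lambda_1$.
\end{enumerate}
\end{theorem}

An exceptional set is unavoidable in (1), since the density of $f_1-f$ contains the factor $|e^{-i\omega}-1|^2$. Part (2) covers all three-dimensional flows. Part (3) applies when $\mu$ satisfies Pesin's entropy formula and the signal determines the state.

Our last result shows that these bounds cannot be improved.

\begin{theorem}\label{thm:sharp}
For each of the following statements there are a flow and a measure as above, and an observable $f$, for which it holds.
\begin{enumerate}
\item The positive exponents $\lambda_1\ge\dots\ge\lambda_u>0$ and $\tau(f)\in(0,\infty)$ take arbitrarily prescribed values, $f$ is analytic, and
\[
h_\mu(f)=h_\mu=\sum_{i=1}^u\min\{\lambda_i,\pi/\tau(f)\}.
\]
\item The observable is of a prescribed Gevrey class $s$, $u=1$, and $h_\mu(f)=\lambda_1=s\pi/\tau(f)$.
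\item The observable is of class $C^\infty$, $h_\mu(f)>0$, and $S_f(\omega)=O(e^{-\omega^2/2})$.
\end{enumerate}
\end{theorem}

Part (1) also delimits Sigeti's relation. No lower bound for $\tau(f)$ follows from the entropy and the exponents. Moreover, for general measures $\lambda_1\tau(f)$ can be arbitrarily large even when $h_\mu(f)=h_\mu>0$, so the entropy in Theorem \ref{thm:exp} (2) cannot be replaced by $\lambda_1$.

Section \ref{sec:main} contains the preliminary lemmas and the proof of Theorem \ref{thm:main}. In Section \ref{sec:analytic} we deduce Theorem \ref{thm:exp} and give examples. In Section \ref{sec:sharp} we construct the flows of Theorem \ref{thm:sharp}.

\section*{Basic notation}
We use the maximum norm $|\cdot|$ on $\R^d$ and $\mathbb{C}^d$, and we fix a Riemannian distance on $M$. The letters $C,c$ denote positive constants that may change from line to line. The Fourier transform is $\hat g(\omega)=\int g(t)e^{i\omega t}dt$. The upper logarithmic density of $E\subset(0,\infty)$ is $\limsup_{R\to\infty}(\log R)^{-1}\int_{E\cap[1,R]}d\omega/\omega$.

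We write $F:=\varphi_1$. For a finite partition $\cP$ we put $\cP^N:=\bigvee_{j=0}^{N-1}F^{-j}\cP$ and $h(F,\cP):=\lim H(\cP^N)/N$, where $H$ is the Shannon entropy. The conditional measures of $\mu$ on the atoms of a measurable partition $\xi$ are denoted by $\mu^\xi_x$.

\section{Decay of power spectra and entropy}\label{sec:main}
In this section we prove Theorem \ref{thm:main}. Subsection \ref{sub:taylor} approximates the past of the signal by polynomials, Subsection \ref{sub:predict} extends the approximation into the future, and Subsection \ref{sub:entropy} estimates the entropy.

Replacing $\varphi_t$ by $\varphi_{at}$ with $a>0$ multiplies the entropies, the exponents and $1/\tau(f)$ by $a$. The map $\varphi_a$ is ergodic for all but countably many $a$ \cite{PS}, so we assume that $F$ is ergodic.

\subsection{Taylor polynomials on strong unstable manifolds}\label{sub:taylor}
Fix $k\ge1$ and $\theta>0$ such that exactly $k$ exponents exceed $\theta$, and such that no multiple $m\theta$ with $m\ge1$ is an exponent. Put
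\[
\eta:=\tfrac13\min_{m\ge1,\ i}|m\theta-\lambda_i|>0,\qquad B:=[-1,1]^k.
\]
For $x,y\in\Lambda$ we write $x_j:=F^{-j}x$, $y_j:=F^{-j}y$, and
\begin{align*}
W(x)&:=\Big\{y\in\Lambda:\limsup_{j\to\infty}\tfrac1j\log\dist(x_j,y_j)\le-\lambda_k\Big\},\\
D(x,y)&:=\sup_{j\ge0}e^{(\theta+\eta)j}\dist(x_j,y_j).
\end{align*}
Since $\theta+3\eta\le\lambda_k$, for $y\in W(x)$ and $l\ge0$ we have
\begin{equation}\label{eq:D}
D(x_l,y_l)\le e^{-\theta l}D(x,y)<\infty .
\end{equation}

By translating finitely many analytic charts, we obtain a Borel family of uniformly bi-Lipschitz analytic parametrizations $\chi_x$, $x\in\Lambda$. They are defined on a fixed cube about $0\in\R^d$ and satisfy $\chi_x(0)=x$. The maps $G_x:=\chi_{x_1}^{-1}\circ F^{-1}\circ\chi_x$ fix $0$, and they are holomorphic and uniformly bounded on a fixed polydisc. Gevrey classes are stable under composition with analytic maps. Hence, on a fixed smaller cube,
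\begin{equation}\label{eq:gevrey}
|\partial^\alpha(f_t\circ\chi_x)|\le C^{|\alpha|+1}\alpha!\,|\alpha|^{(s-1)|\alpha|}\qquad(x\in\Lambda,\ 0\le t\le1).
\end{equation}

For a scalar or $\R^d$-valued power series $v=\sum v_\alpha z^\alpha$ in $z\in\R^k$, put
\[
\|v\|_j:=\sum_\alpha|v_\alpha|\,e^{\theta j|\alpha|}.
\]
These norms are submultiplicative on scalar series. By Cauchy's estimates there is a small $\delta_0>0$ such that $N_x:=G_x-DG_x(0)$ satisfies
\begin{equation}\label{eq:quadratic}
\|N_x(v)-N_x(v')\|_j\le C\max\{\|v\|_j,\|v'\|_j\}\,\|v-v'\|_j
\end{equation}
whenever $\|v\|_j,\|v'\|_j\le\delta_0$. We take $\delta_0$ smaller than $1$ and than the radii of the cubes above.

The next lemma replaces a non-stationary normal form (compare \cite{JV}). We prove it by the Lyapunov--Perron method, applied to each homogeneous part. The underlying fact, that jets of order $m$ scale by $m$-th powers, is used at periodic points in \cite{Ish} to study bounded composition operators.

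\begin{lemma}\label{lem:param}
For almost every $x$ there are a number $\delta(x)>0$ and $\R^d$-valued power series $\psi_j$, $j\ge0$, without constant term, all measurable in $x$, such that $\gamma_x:=\chi_x\circ\psi_0$ has the following properties.
\begin{enumerate}
\item For all $j\ge0$, we have $\|\psi_j\|_j\le\delta_0$ and $F^{-j}\circ\gamma_x=\chi_{x_j}\circ\psi_j$ on $B$.
\item If $y\in\Lambda$ and $D(x,y)\le\delta(x)$, then $y\in\gamma_x(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_j:=DG_{x_j}(0)$. Put $A_{j,l}:=A_{j-1}\cdots A_l$ for $j\ge l$, and $A_{j,l}:=A_{l,j}^{-1}$ for $j<l$. For each distinct exponent $\lambda$, let $\Pi^\lambda_l$ be the Oseledets projection at $x_l$, read in the chart. By Lyapunov regularity (see \cite{BP}), for almost every $x$ there is $L=L(x)$ with
\begin{equation}\label{eq:oseledets}
\|A_{j,l}\Pi_l^\lambda\|\le Le^{-\lambda(j-l)+\eta|j-l|+\eta l}\qquad(j,l\ge0).
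\end{equation}
Let $\Pi:=\sum_{\lambda>\theta}\Pi_0^\lambda$. Its range $E$ has dimension $k$.

For a sequence $v=(v_j)_{j\ge0}$ of series without constant term, put $\|v\|_*:=\sup_je^{\eta j}\|v_j\|_j$. Denote the homogeneous part of degree $m$ by a superscript $m$, and define
\[
(\Gamma v)_j^m:=\sum_{\lambda>m\theta}\ \sum_{0\le l<j}A_{j,l+1}\Pi_{l+1}^\lambda v_l^m-\sum_{\lambda<m\theta}\ \sum_{l\ge j}A_{j,l+1}\Pi_{l+1}^\lambda v_l^m .
\]
We have $\|v_l^m\|_j=e^{m\theta(j-l)}\|v_l^m\|_l$, and in both sums $(m\theta-\lambda)(j-l)\le-3\eta|j-l|$. By \eqref{eq:oseledets}, each term has $\|\cdot\|_j$-norm at most $CLe^{-2\eta|j-l|+\eta l}\|v_l^m\|_l$, with $C$ independent of $m$. Summing over $m$ and $l$ gives
\begin{equation}\label{eq:green}
\|\Gamma v\|_*\le CL\sup_le^{2\eta l}\|v_l\|_l .
\end{equation}
When the right side is finite, the definition gives $(\Gamma v)_{j+1}=A_j(\Gamma v)_j+v_j$.

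Write $N(v):=(N_{x_j}(v_j))_j$. By \eqref{eq:quadratic} and \eqref{eq:green}, there is $\delta_1=\delta_1(x)\in(0,\delta_0]$ such that $\Gamma N$ is $\frac12$-Lipschitz on the ball $\|v\|_*\le\delta_1$. Let $J\colon\R^k\to E$ be a linear isomorphism, and put $\ell_j(z):=A_{j,0}Jz$. By \eqref{eq:oseledets}, we can choose $J$ so small that $\|\ell\|_*\le\delta_1/2$. Then the equation $\psi=\ell+\Gamma N(\psi)$ has a solution in the ball. It satisfies $\psi_{j+1}=G_{x_j}\circ\psi_j$, which proves (1). Also $D\psi_0(0)=J$, because $N(\psi)$ has no linear terms.

For (2), consider sequences $w_j\in\R^d$ such that
\begin{equation}\label{eq:orbit}
w_{j+1}=G_{x_j}(w_j),\qquad\sup_je^{(\theta+\eta)j}|w_j|\le\delta_1 .
\end{equation}
We regard the vectors $w_j$ and $N_{x_j}(w_j)$ as series of degree one by multiplying them by $z_1$. Then \eqref{eq:quadratic} and \eqref{eq:green} still hold. The sequence $e:=w-\Gamma N(w)$ satisfies $e_{j+1}=A_je_j$ and $\|e\|_*<\infty$. For $\lambda<\theta$, \eqref{eq:oseledets} gives $|\Pi_0^\lambda e_0|\le Le^{(\lambda+2\eta)j}|e_j|\to0$. Moreover $\Pi(\Gamma N(w))_0=0$. Hence $e_j=A_{j,0}\Pi w_0$. Since $\Gamma N$ is a contraction, a solution of \eqref{eq:orbit} is determined by $\Pi w_0$.

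For $z\in B$, the sequence $(\psi_j(z))_j$ solves \eqref{eq:orbit}. By the inverse function theorem, $\Pi\psi_0(B)$ is a neighborhood of $0$ in $E$. If $D(x,y)$ is small enough, then $w_j:=\chi_{x_j}^{-1}(y_j)$ also solves \eqref{eq:orbit}, and $\Pi w_0=\Pi\psi_0(z)$ for some $z\in B$. Thus $y=\gamma_x(z)$. All the choices above can be made measurably in $x$.
\end{proof}

\begin{lemma}\label{lem:taylor}
There is $C_1\ge1$ with the following property. For $n\ge1$, $t\le0$ and almost every $x$, there is a polynomial $p$ on $\R^k$ of degree less than $n$, with coefficients measurable in $x$, such that
\[
\sup_B|f_t\circ\gamma_x-p|\le2\,\big(C_1n^{s-1}e^{\theta t}\big)^n .
\]
\end{lemma}

\begin{proof}
Let $j:=\lceil-t\rceil$, so that $f_t\circ\gamma_x=(f_{t+j}\circ\chi_{x_j})\circ\psi_j$. Let $T$ be the Taylor polynomial of $f_{t+j}\circ\chi_{x_j}$ at $0$ of degree less than $n$. On $B$ we have $|\psi_j|\le\delta_0e^{-\theta j}$. Hence \eqref{eq:gevrey} and $\|\psi_j\|_j\le\delta_0$ give
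\[
\sup_B|f_t\circ\gamma_x-T\circ\psi_j|\le(C_1n^{s-1}e^{-\theta j})^n,\qquad\|T\circ\psi_j\|_j\le(C_1n^{s-1})^n .
\]
Let $p$ be the part of $T\circ\psi_j$ of degree less than $n$. The remaining part is bounded on $B$ by $e^{-\theta jn}\|T\circ\psi_j\|_j$. Since $-j\le t$, the claim follows.
\end{proof}

\subsection{Approximation of the future of a stationary process}\label{sub:predict}
Krein's theorem \cite{Kr} says that the future of a stationary process lies in the closed span of its past when the logarithmic integral of the spectral density diverges. We need a version that takes the speed of divergence into account.

\begin{lemma}\label{lem:predict}
Let $0<\tau'<\tau(f)$ and $\varepsilon>0$. There are arbitrarily large $Y$ with the following property. Let $(v_t)_{t\in\R}$ be a curve in a complex Hilbert space with $\langle v_t,v_{t'}\rangle=\int e^{-i\omega(t-t')}d\sigma_f$, and let $\cH$ be a linear subspace. If $\dist(v_t,\cH)\le2e^{Yt}$ for all $t\le0$, then
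\[
\dist(v_t,\cH)\le\varepsilon\qquad\text{for }0\le t\le\frac{\tau'}\pi\log Y .
\]
\end{lemma}

\begin{proof}
Write $S=S_f$. Let $w$ be a unit vector orthogonal to $\cH$, and put $c(t):=\langle v_t,w\rangle$. We must show that $|c(t)|\le\varepsilon$ in the stated range. All estimates below are uniform in $(v_t)$, $\cH$ and $w$. We have $|c|\le\|f\|_{L^2(\mu)}$, and $|c(t)|\le2e^{Yt}$ for $t\le0$. The map $v_t\mapsto e^{-i\omega t}$ extends to an isometry from the closed span of the curve into $L^2(\sigma_f)$. Therefore
\[
c(t)=\int e^{-i\omega t}q(\omega)\,d\sigma_f(\omega),\qquad\int|q|^2d\sigma_f\le1 .
\]
The function $\Phi(\zeta):=\int c(t)e^{i\zeta t}dt$ is holomorphic in the strip $0<\operatorname{Im}\zeta<Y$, and
\begin{equation}\label{eq:Phi}
|\Phi(a+iy)|\le\frac{\|f\|_{L^2(\mu)}}y+\frac2{Y-y}.
\end{equation}
As $y\downarrow0$, uniformly in $a\in\R$,
\[
\Phi(a+iy)=\int c(t)e^{iat-y|t|}dt+O(y)=\int\frac{2y\,q(\omega)}{(a-\omega)^2+y^2}\,d\sigma_f(\omega)+O(y).
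\]
By Fatou's theorem on Poisson integrals, $\Phi(a+iy)\to2\pi q(a)S(a)$ for almost every $a$. The same formula shows that $\Phi(\cdot+iy)$ stays bounded in $L^1+L^\infty$.

Put $Y':=Y/2$. The harmonic measure of the strip $0<\operatorname{Im}\zeta<Y'$ at the point $a+i$ has the density
\[
P_a(\omega)=\frac{\sin(\pi/Y')}{2Y'\big(\cosh(\pi(\omega-a)/Y')-\cos(\pi/Y')\big)}\le\frac1\pi
\]
on the real line. Let $Y$ be large and $0<y<1$. By \eqref{eq:Phi}, the subharmonic function $\log|\Phi(\cdot+iy)|$ is bounded above on this strip and is nonpositive on its upper edge. Hence
\[
\log|\Phi(a+i+iy)|\le\int P_a(\omega)\log|\Phi(\omega+iy)|\,d\omega .
\]
The functions $\log^+|\Phi(\cdot+iy)|$ are uniformly integrable for the finite measure $P_a\,d\omega$. We let $y\downarrow0$ and apply Fatou's lemma to the negative parts. Since
\[
\log(2\pi|q|S)\le2\pi^2|q|^2S+\tfrac12S-\tfrac12\log^+(1/S),
\]
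we obtain, with $C$ independent of $a$ and $Y$,
\begin{equation}\label{eq:jensen}
\log|\Phi(a+i)|\le C-\frac12\int P_a(\omega)\log^+\frac1{S(\omega)}\,d\omega .
\end{equation}

Let $I(R):=\int_0^R\log^+(1/S)(1+\omega^2)^{-1}d\omega$. If $I(R)=\infty$ for some $R$, then \eqref{eq:jensen} gives $\Phi=0$, so $c=0$ and we are done. Otherwise, fix $\tau''$ with $\tau'<\tau''<\tau(f)$. There are arbitrarily large $R$ with
\begin{equation}\label{eq:R}
I(R)-I\big((\log R)^2\big)\ge\tau''\log R .
\end{equation}
Indeed, if $\tau(f)<\infty$, the subtracted term is $O(\log\log R)$. If $\tau(f)=\infty$, we take large $R$ at which $I(r)/\log r$ attains its maximum over $2\le r\le R$, and the subtracted term is $o(I(R))$.

For such $R$ we set $Y:=R\log R$. If $|a|\le\log R$ and $(\log R)^2\le|\omega|\le R$, then
\[
P_a(\omega)\ge\frac{1-o(1)}{\pi(1+\omega^2)}\qquad(R\to\infty).
\]
Since $S$ is even, \eqref{eq:jensen} and \eqref{eq:R} give
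\begin{equation}\label{eq:small}
|\Phi(a+i)|\le Y^{-\tau''/\pi+o(1)}\qquad(|a|\le\log R).
\end{equation}

Let $\rho$ be the centered Gaussian density of variance $b^2$. Since $|c(t)-c(t')|\le\|f_{t-t'}-f\|_{L^2(\mu)}$, we can fix $b>0$, depending only on $f$ and $\varepsilon$, such that $|c*\rho-c|\le\varepsilon/2$. The Fourier transform of $e^{-t}(c*\rho)(t)$ is $\Phi(a+i)e^{-b^2(a+i)^2/2}$. By Fourier inversion, \eqref{eq:small} and \eqref{eq:Phi},
\[
|(c*\rho)(t)|\le C_b\,e^t\Big(Y^{-\tau''/\pi+o(1)}+e^{-b^2(\log R)^2/4}\Big).
\]
For large $R$, this is at most $\varepsilon/2$ whenever $e^t\le Y^{\tau'/\pi}$.
\end{proof}

\subsection{Entropy along strong unstable manifolds}\label{sub:entropy}
We use the following part of the theory of Ledrappier and Young \cite[Theorem C$'$ and Sections 7 and 9]{LY}. There is a measurable partition $\xi$ of $\Lambda$ such that $F^{-1}\xi$ refines $\xi$, the atom $\xi(x)$ is contained in $W(x)$ for almost every $x$, and
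\begin{equation}\label{eq:LY}
h_\mu-\sum_{i=k+1}^u\lambda_i\le H(F^{-1}\xi\mid\xi)\le h_\mu .
\end{equation}
Their theorem concerns $C^2$ diffeomorphisms of closed manifolds and allows zero exponents. We reduce to that case by cutting off the vector field outside a neighborhood of $\Lambda$ and doubling a larger compact neighborhood with smooth boundary. Every $F^{-l}\xi$ with $l\ge0$ has the same three properties as $\xi$.

\begin{lemma}\label{lem:entropy}
For all finite partitions $\cP$, $\cQ$ and all $N\ge1$,
\begin{align}
\frac1NH(\cQ^N\mid\xi)&\ge H(F^{-1}\xi\mid\xi)-H(F^{-1}\xi\mid\xi\vee\cQ),\label{eq:lower}\\
h(F,\cP)&\le\liminf_{N\to\infty}\frac1NH(\cP^N\mid\xi)+\sum_{i=k+1}^u\lambda_i .\label{eq:upper}
\end{align}
\end{lemma}

\begin{proof}
By the chain rule,
\[
NH(F^{-1}\xi\mid\xi)=H(F^{-N}\xi\mid\xi)\le H(\cQ^N\mid\xi)+\sum_{j=0}^{N-1}H\big(F^{-j-1}\xi\mid F^{-j}(\xi\vee\cQ)\big).
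\]
This gives \eqref{eq:lower}. Let $\varepsilon>0$. Since $H(F^{-1}\xi\mid\xi)$ is finite, martingale convergence provides a finite refinement $\cQ$ of $\cP$ with $H(F^{-1}\xi\mid\xi\vee\cQ)<\varepsilon$. Then
\[
N\big(H(F^{-1}\xi\mid\xi)-\varepsilon\big)\le H(\cQ^N\mid\xi)\le H(\cP^N\mid\xi)+H(\cQ^N)-H(\cP^N).
\]
Dividing by $N$ and using $h(F,\cQ)\le h_\mu$ and \eqref{eq:LY}, we obtain \eqref{eq:upper}.
\end{proof}

We also use Warren's bound \cite{Wa}, in the form that allows zero signs \cite{PR}: the signs of $q\ge1$ real polynomials of degree at most $n\ge1$ form at most $(C_kqn)^k$ different vectors as the argument runs over $\R^k$. It plays the role that the degree plays in Gromov's bound for the entropy of algebraic maps \cite{Gr}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the number of exponents greater than $s\pi/\tau(f)$. If $k=0$, then \eqref{eq:main} follows from Ruelle's inequality. Otherwise choose $0<\tau'<\tau(f)$ with $s\pi/\tau'<\lambda_k$, and choose $\theta\in(s\pi/\tau',\lambda_k)$ such that no positive multiple of $\theta$ is an exponent. The preceding results apply to $k$ and $\theta$.

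Let $\cP$ be the partition generated by the sets $\{f_{t_i}>a_i\}$, $1\le i\le m$, where $\mu(f=a_i)=0$. Such partitions form a directed family that generates $\cA_f$, so $h_\mu(f)$ is the supremum of $h(F,\cP)$ over them. Shifting $\cP$ by a power of $F$, we may assume that all $t_i\ge0$. Fix a small $\varepsilon>0$.

Consider the probability measure $d\nu(x,y):=d\mu_x^\xi(y)\,d\mu(x)$ on $\Lambda\times\Lambda$, whose two marginals are $\mu$. Put
\[
\Omega:=\{(x,y):D(x,y)\le\delta(x)\}.
\]
Replacing $\xi$ by $F^{-l}\xi$ replaces $\nu$ by its image $\nu_l$ under $F^{-l}\times F^{-l}$. By \eqref{eq:D}, for every $c>0$,
\[
1-\nu_l(\Omega)\le\mu(\delta<c)+\nu(D>ce^{\theta l}).
\]
We may therefore assume that $\nu(\Omega)\ge1-\varepsilon$. By Lemma \ref{lem:param} (2), there is a measurable map $z\colon\Omega\to B$ with $y=\gamma_x(z(x,y))$ almost everywhere.

Let $\cH_n\subset L^2(\nu)$ be the space of functions that agree on $\Omega$ with $p_x(z(x,y))$, where $p_x$ is a polynomial of degree less than $n$ with coefficients measurable in $x$. No condition is imposed outside $\Omega$. Take $Y$ from Lemma \ref{lem:predict} and put
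\[
n:=\lceil Y/\theta\rceil,\qquad T_n:=\theta^{-1}\log(C_1n^{s-1}),\qquad v_t(x,y):=f_{t-T_n}(y).
\]
By Lemma \ref{lem:taylor}, $\dist(v_t,\cH_n)\le2e^{\theta nt}\le2e^{Yt}$ for $t\le0$. By Lemma \ref{lem:predict}, the function $f_t(y)$ is within distance $\varepsilon$ of $\cH_n$ for $0\le t\le(\tau'/\pi)\log Y-T_n$. Since $1/\theta<\tau'/(s\pi)$, the right endpoint is at least $(\tau'/(s\pi))\log n-O(1)$. Consequently there are an integer
\begin{equation}\label{eq:N}
N=\frac{\tau'}{s\pi}\log n+O(1)
\end{equation}
and real polynomials $p_x^{ij}$ of degree less than $n$, for $1\le i\le m$ and $0\le j<N$, such that
\[
\int_\Omega\big|f_{t_i+j}(y)-p_x^{ij}(z(x,y))\big|^2d\nu\le4\varepsilon^2 .
\]

Let $b_{ij}$ be the indicator of the event $f_{t_i+j}(y)>a_i$. Let $b'_{ij}$ be the indicator of the event that $(x,y)\in\Omega$ and $p_x^{ij}(z(x,y))>a_i$. Chebyshev's inequality gives
\[
\nu(b_{ij}\ne b_{ij}')\le\beta:=5\varepsilon+\max_i\mu\big(|f-a_i|\le\sqrt\varepsilon\big).
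\]
We have $\beta\to0$ as $\varepsilon\to0$, and we assume that $\beta<1/2$. For fixed $x$, the vector $b'=(b'_{ij})$ takes at most $1+(C_kmNn)^k$ values by Warren's bound. The vector $b=(b_{ij})$ is determined by $b'$ and the positions where the two differ. With $H_2$ denoting the binary entropy function, it follows that
\[
H(\cP^N\mid\xi)=H_\nu(b\mid x)\le\log\big(1+(C_kmNn)^k\big)+mNH_2(\beta).
\]
We divide by $N$ and let $Y\to\infty$ through the values given by Lemma \ref{lem:predict}. By \eqref{eq:N} and \eqref{eq:upper},
\[
h(F,\cP)\le\frac{ks\pi}{\tau'}+mH_2(\beta)+\sum_{i=k+1}^u\lambda_i .
\]
Finally we let $\varepsilon\to0$, take the supremum over $\cP$, and let $\tau'\to\tau(f)$. This gives \eqref{eq:main}.
\end{proof}

\section{Exponential tails for analytic observables}\label{sec:analytic}
In this section we prove Theorem \ref{thm:exp} and apply it to two standard classes of flows.

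\subsection{Bounds for the spectral density}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
(1) Theorem \ref{thm:main} gives $\tau(f)\le\pi u/h_\mu(f)$. In particular $\log S_f$ is locally integrable. By the definition of $\tau(f)$, for $A>0$ the set where $S_f(\omega)<e^{-A\omega}$ has upper logarithmic density at most $\tau(f)/A$. This proves the lower bound for $S_f$.

By compactness, the functions $t\mapsto f_t(x)$, $x\in\Lambda$, are holomorphic and uniformly bounded on some disc $|t|<b$. Cauchy's estimates give $\int\omega^{2n}d\sigma_f\le C(n!)^2b^{-2n}$, and hence $\int\cosh(b\omega)\,d\sigma_f<\infty$. So $S_f(\omega)\le e^{-b\omega}$ outside a set of finite Lebesgue measure, and $\tau(f)\ge b$.

(2) We use the constructions of Section \ref{sec:main} with $k=u=1$ and any admissible $\theta$. By \eqref{eq:LY}, $H(F^{-1}\xi\mid\xi)=h_\mu$. Let $Z'$ be a set of positive measure. Almost every backward orbit returns infinitely often to a subset of $Z'$ on which $\delta$ is bounded below. So \eqref{eq:D} and Lemma \ref{lem:param} show that, for almost every $x$,
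\begin{equation}\label{eq:cover}
W(x)\subset\bigcup_{l\ge0,\ x_l\in Z'}F^l\big(\gamma_{x_l}(B)\cap\Lambda\big).
\end{equation}

Let $Z$ be the set of $x$ for which $f_t\circ\gamma_x$ is constant for every $t\le0$. Suppose that $\mu(Z)>0$. By \eqref{eq:cover}, for almost every $x$ and every $y\in W(x)$ we have $f_t(y)=f_t(x)$ for all sufficiently negative $t$. By analyticity this holds for all $t$. Thus the signal is constant on almost every atom of $\xi$, and \eqref{eq:upper} gives $h_\mu(f)=0$, a contradiction.

Hence $\mu(Z)=0$. A nonconstant analytic function on an interval has countable level sets. Let $\zeta$ be the partition obtained by dividing each atom of $\xi$ according to the signal $(f_t)_{t\in\R}$. By \eqref{eq:cover} with $Z'=\Lambda\setminus Z$, almost every atom of $\zeta$ is countable. So $m(x):=\mu_x^\zeta(\{x\})$ is positive almost everywhere. Since $F^{-1}\zeta$ refines $\zeta$,
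\[
m(x)=\mu_x^\zeta\big((F^{-1}\zeta)(x)\big)\,m(Fx).
\]
The functions $m$ and $m\circ F$ have the same integral, so the first factor equals $1$ almost everywhere. Therefore $H(F^{-1}\xi\mid\xi\vee\cA_f)=0$. For $\varepsilon>0$, martingale convergence gives a finite $\cA_f$-measurable partition $\cQ$ with $H(F^{-1}\xi\mid\xi\vee\cQ)<\varepsilon$. Then \eqref{eq:lower} gives $h_\mu(f)\ge h(F,\cQ)\ge h_\mu-\varepsilon$.

(3) Under this hypothesis, every minimum in \eqref{eq:main} must equal $\lambda_i$.
\end{proof}

\subsection{Flows with completely positive entropy}
If $(\varphi_t,\mu)$ is a $K$-flow, then every nontrivial factor has positive entropy. So $\tau(f)<\infty$ for every Gevrey observable that is not constant on $\Lambda$, and Theorem \ref{thm:exp} applies to every analytic one. This includes mixing analytic Anosov flows with Gibbs measures, which are Bernoulli \cite{Ra}.

\subsection{Three-dimensional flows}
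If $d=3$ and $h_\mu>0$, then one exponent is zero, and Ruelle's inequality for $F$ and $F^{-1}$ shows that $u=1$. As an example, consider the Lorenz system
\[
\dot x=10(y-x),\qquad\dot y=28x-y-xz,\qquad\dot z=xy-\tfrac83z
\]
with the observable $f=x$. The signal determines $y$ by the first equation, and then $z$ by the second unless $x$ vanishes identically. The only bounded orbit with $x\equiv0$ is the origin. Hence $h_\mu(f)=h_\mu$, and $\tau(f)\le\pi/h_\mu$ for every ergodic measure of positive entropy.

\section{Flows that attain the bound}\label{sec:sharp}
In this section we prove Theorem \ref{thm:sharp}. Our signals are superpositions of pulses whose amplitudes are read from a chaotic map. The pulse must decay fast enough to offset the growth of the iterates in the complex domain. A similar balance governs holomorphic functions on flat bundles over annuli \cite{De,Za}.

\subsection{A pulse with an exponential spectrum}
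Let $K_\alpha$ be the modified Bessel function of the second kind. For $\kappa>0$ put
\[
g(t):=K_1(2\cosh\kappa t).
\]

\begin{lemma}\label{lem:pulse}
The function $g$ is holomorphic in the strip $|\operatorname{Im}t|<\pi/(3\kappa)$, where it satisfies $|g(t)|\le C\exp(-ce^{\kappa|\operatorname{Re}t|})$. Moreover,
\[
ce^{-\pi|\omega|/(2\kappa)}\le\hat g(\omega)\le Ce^{-\pi|\omega|/(2\kappa)}\qquad(\omega\in\R).
\]
\end{lemma}

\begin{proof}
The first claim follows from $|K_1(\zeta)|\le Ce^{-\operatorname{Re}\zeta}$ for $\operatorname{Re}\zeta\ge1$. Nicholson's formula \cite[\S13.72]{Wat} reads
\[
K_\alpha(1)K_{\alpha'}(1)=2\int_0^\infty K_{\alpha+\alpha'}(2\cosh t)\cosh\big((\alpha-\alpha')t\big)\,dt .
\]
It gives $\hat g(\omega)=\kappa^{-1}|K_\alpha(1)|^2$ with $\alpha=\frac12+i\omega/(2\kappa)$. If $K_\alpha(1)$ vanished, then $K_\alpha(e^x)$ would be a Dirichlet eigenfunction of $-d^2/dx^2+e^{2x}$ on $(0,\infty)$ with eigenvalue $-\alpha^2$. This is impossible, because $-\alpha^2$ is not a positive real number. Finally, the power series of $K_\alpha$ gives
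\[
2K_\alpha(1)=2^\alpha\Gamma(\alpha)(1+o(1))+2^{-\alpha}\Gamma(-\alpha)(1+o(1))\qquad(|\omega|\to\infty),
\]
where $\Gamma$ is now Euler's function. By Stirling's formula the first term dominates, and $\hat g(\omega)\sim(\pi/\kappa)e^{-\pi|\omega|/(2\kappa)}$.
\end{proof}

\subsection{Suspension flows}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) Let $\tau$ be the prescribed rate, and put $\kappa:=\pi/\tau$. For each $i$, take $(\Sigma_i,U_i,m_i,r_i,p_i)$ from Lemma \ref{lem:maps} below, applied to $\lambda_i$ and $\kappa$. Let $M_i$ be the quotient of $\Sigma_i\times\R$ by $(w,v+r_i)\sim(U_iw,v)$. We give it the flow $v\mapsto v+t$ and the measure $\mu_i:=m_i\otimes dv/r_i$. The exponents are $\lambda_i,0,-\lambda_i$, and the entropy is $\min\{\lambda_i,\kappa\}$. Define
\begin{equation}\label{eq:series}
f^{(i)}(w,v):=\sum_{j\in\Z}g(v-jr_i)\,p_i(U_i^jw).
\end{equation}
The series respects the identification. By Lemma \ref{lem:pulse} and Lemma \ref{lem:maps} (3), it converges locally uniformly on a complex neighborhood of $\operatorname{supp}m_i\times\R$. So $f^{(i)}$ is an analytic observable.

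Let $c_j:=\int p_i\cdot(p_i\circ U_i^j)\,dm_i$. The autocorrelation function of $f^{(i)}$ is $r_i^{-1}\sum_jc_j(g*g)(t-jr_i)$. Hence its power spectrum has the density
\[
\hat g(\omega)^2q_i(\omega),\qquad q_i(\omega):=\frac1{2\pi r_i}\sum_jc_j\cos(jr_i\omega).
\]
The function $q_i$ is periodic, analytic, nonnegative and not identically zero. In particular $\int|\log q_i|(1+\omega^2)^{-1}d\omega<\infty$.

Consider the product flow on $M:=\prod M_i$ and the observable $f:=\sum f^{(i)}$. The phase $(v_i)_i$ moves by a linear flow on the torus $\prod\R/r_i\Z$. We decompose $\bigotimes\mu_i$ according to the orbit closure of the phase. In each component, given the phase $(v_i)\in\prod[0,r_i)$, the points $w_i$ are independent with laws $m_i$. Each component projects onto $\mu_i$ for every $i$.

The components are ergodic. Indeed, since the $U_i$ are mixing, a bounded function $a(v)\prod b_i(w_i)$ in which some $b_i$ has mean zero has autocorrelations tending to zero. It is therefore orthogonal to all invariant functions. So an invariant function depends only on the phase, and is constant. The components are isomorphic to one another through the action of $\R^u$ on $M$. Thus they all have the entropy $\sum\min\{\lambda_i,\kappa\}$ of the product. By Fubini's theorem, we can choose a component $\mu$ for which the sets $r_i\Z-v_i$ are pairwise disjoint almost surely.

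Since the $p_i$ have mean zero, the signals of different $f^{(i)}$ are uncorrelated. Hence $S_f=\hat g^2\sum q_i$, and Lemma \ref{lem:pulse} gives $\tau(f)=\pi/\kappa=\tau$. The signal of $f$ is the convolution of $g$ with
\[
\sum_{i,j}p_i(U_i^jw_i)\,\delta_{jr_i-v_i}.
\]
Convolution with $g$ is injective on tempered distributions, because $g$ is a Schwartz function and $\hat g$ has no zeros. So the signal and the phase determine all the numbers $p_i(U_i^jw_i)$, and hence the point of $M$ up to $4^u$ choices. The phase factor has zero entropy, and finite extensions preserve entropy. Therefore $h_\mu(f)=h_\mu$.

(2) Take $u=1$, the toral automorphism $U$ and the function $p$ from the proof of Lemma \ref{lem:maps}, and $r=1$. Then $h_\mu=\lambda_1=\ell$, the exponent of $U$. Define $f$ by \eqref{eq:series} with $\kappa:=\ell/s$. For $v$ in a bounded interval, a derivative of $f$ of order $a$ in $w$ and order $b$ in $v$ is bounded by
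\[
C^{a+b+1}b!\sum_je^{a\ell|j|}\exp(-ce^{\ell|j|/s})\le(C')^{a+b+1}\,b!\,(a!)^s .
\]
So $f$ is of Gevrey class $s$. As in (1), $h_\mu(f)=\ell$ and $\tau(f)=\pi/\kappa=s\pi/\ell$.

(3) Use the same flow with $g(t)=e^{-t^2}$. The series \eqref{eq:series} converges with all its derivatives. Since $\hat g(\omega)=\sqrt\pi e^{-\omega^2/4}$ has no zeros, the argument in (1) gives $h_\mu(f)=\ell$ and $S_f(\omega)=O(e^{-\omega^2/2})$.
\end{proof}

It remains to construct the maps that were suspended.

\begin{lemma}\label{lem:maps}
Let $\lambda,\kappa>0$. There are an analytic diffeomorphism $U$ of a surface $\Sigma$, a mixing invariant probability measure $m$ with compact support, a number $r>0$, and an analytic function $p$ on $\Sigma$, with the following properties.
\begin{enumerate}
\item The exponents of $(U,m)$ are $\pm\lambda r$, and its entropy is $r\min\{\lambda,\kappa\}$.
\item The function $p$ has mean zero, positive variance and exponentially decaying autocorrelations. The sequence $(p(U^jw))_{j\in\Z}$ determines $w$ up to at most four choices.
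\item For every $\varepsilon>0$ there is a complex neighborhood of $\operatorname{supp}m$ on which all $p\circ U^j$, $j\in\Z$, are holomorphic and satisfy $|p\circ U^j|\le C_\varepsilon\exp(\varepsilon e^{\kappa r|j|})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\lambda\le\kappa$. Let $\Sigma=\R^2/\Z^2$ with Lebesgue measure, $U(x,y)=(3x-y,x)$, and $p=\cos2\pi x$. The entropy and the positive exponent both equal $\ell=\log\frac{3+\sqrt5}2$. Put $r:=\ell/\lambda$. We have $p(U^jw)=\cos(2\pi n_j\cdot w)$, where the vectors $n_j\in\Z^2$ are distinct up to sign and $|n_j|\le Ce^{\ell|j|}\le Ce^{\kappa r|j|}$. Also $p(U^{-1}w)=\cos2\pi y$. Properties (1)--(3) follow.

Now let $\lambda>\kappa$. For $n\ge2$ and $a\ge4$, consider the H\'enon map
\[
U(x,y)=(aT(x)-y,\,x)
\]
of $\Sigma=\R^2$, where $T$ is the Chebyshev polynomial defined by $T(\cos\vartheta)=\cos n\vartheta$. For $0\le i<n$, let $J_i:=[(i+\frac13)\pi/n,\,(i+\frac23)\pi/n]$. The polynomial $T$ maps $\cos J_i$ bijectively onto $[-\frac12,\frac12]$, with inverse $\beta_i$, and
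\[
\frac{\sqrt3}2\,n\le|T'(\cos\vartheta)|\le\frac n{\sin\vartheta}\qquad(\vartheta\in J_i).
\]
For each sequence $(i_j)\in\{0,\dots,n-1\}^\Z$, the system
\[
x_j=\beta_{i_j}\big((x_{j-1}+x_{j+1})/a\big)\qquad(j\in\Z)
\]
is a fixed point equation for a contraction of $[-1,1]^\Z$ with ratio less than $\frac12$. Its solution is continuous in $a$, and the dependence of $x_0$ on $i_j$ decays exponentially in $|j|$. The map $(i_j)\mapsto(x_0,x_{-1})$ is injective and conjugates the shift to the restriction of $U$ to a compact set. Let $m$ be the image of the uniform Bernoulli measure, and let $p:=x-\int x\,dm$. Then the entropy is $\log n$, and (2) holds.

Put $b_j:=aT'(x_j)$, so that $|b_j|\ge6$. By contraction, the recursion $\varrho_j=b_j-1/\varrho_{j-1}$ has a unique solution with $|\varrho_j|\ge2$ for all $j$. The derivative of $U$ at $(x_j,x_{j-1})$ sends $(\varrho_{j-1},1)$ to $\varrho_{j-1}(\varrho_j,1)$. Since $U$ preserves area, its exponents are $\pm\ell(a,n)$, where $\ell(a,n):=\int\log|\varrho_0|\,dm$. This number is continuous in $a$ and tends to infinity with $a$. On each $J_i$ the sine varies by a factor of at most $2$. Hence
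\[
\ell(4,n)\le\log(10n)+\frac3\pi\int_0^\pi\log\frac1{\sin\vartheta}\,d\vartheta=\log n+O(1).
\]
As $\lambda/\kappa>1$, we can choose a large $n$ and then $a\ge4$ such that $\ell(a,n)=(\lambda/\kappa)\log n$. Property (1) holds with $r:=(\log n)/\kappa$.

Finally, $U^{\pm1}$ are polynomial maps of degree $n$. For a large constant $C$, the function $V(w):=\log^+|w|+C$ therefore satisfies $V\circ U^{\pm1}\le nV$ on $\mathbb{C}^2$. Given $j_0$, take a complex neighborhood of $\operatorname{supp}m$ on which $|U^jw|\le2$ for $|j|\le j_0$. There $V(U^jw)\le(C+1)n^{|j|-j_0}$ for $|j|\ge j_0$. Since $n=e^{\kappa r}$, taking $j_0$ large proves (3).
\end{proof}

\end{document}
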